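\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bE}{\boldsymbol{E}}
\newcommand{\bR}{\boldsymbol{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}

\begin{document}

\title{On the Optimality of Product-Space Rates for Channels with Mismatched Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Converse theorems are proved for discrete memoryless channels whose decoder maximizes a given real-valued additive metric. For the mismatched cognitive multiple-access channel, Somekh-Baruch's superposition coding inner bound, applied to blocks of growing length, is shown to be the capacity region, with a strong converse. This holds under an explicit regularity condition. The condition is met by every channel if the metric is rational, and by every metric if some output letter can be reached from all inputs. Specializing to a single user proves the Csisz\'ar--Narayan conjecture in these cases and for all binary-input channels. For channels with no zero transition probabilities the strong converse is exponential. Two further results need no regularity: the $\epsilon$-capacity region does not depend on $\epsilon$, and the Csisz\'ar--Narayan rate is the limit of the mismatch capacity under vanishing added noise.
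\end{abstract}

\section{Introduction}

In mismatched decoding the receiver selects the codeword that maximizes a prescribed additive metric $q$, and only the codebook can be adapted to the channel $W$. The largest rate of reliable communication under this constraint is the mismatch capacity $C_q(W)$. A survey is given in \cite{Survey}.

The basic lower bound for the discrete memoryless channel (DMC) is the LM rate of Csisz\'ar and K\"orner \cite{CK81} and Hui \cite{Hui}. Csisz\'ar and Narayan \cite{CN} showed that it can be improved by applying it to blocks of $k$ letters. They conjectured that the resulting product-space rate $C_q^{(\infty)}(W)$ equals $C_q(W)$, and proved this for erasures-only metrics.

Other improvements come from multi-user coding, beginning with Lapidoth's work on the multiple-access channel (MAC) \cite{Lapidoth}. Somekh-Baruch \cite{SB13} introduced the mismatched cognitive MAC and derived inner bounds for it by superposition coding and by binning, together with single-user rates. Superposition coding was studied concurrently, and refined, by Scarlett, Martinez and Guill\'en i F\`abregas \cite{SMG}. It can beat the LM rate even for binary inputs \cite{Counter}.

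On the converse side there are single-letter upper bounds \cite{KG,SB22} and an information-spectrum formula \cite{SB15}. The work closest to the present one is Somekh-Baruch's \cite{SB18}. It shows that $C_q^{(\infty)}(W)$ cannot be exceeded if the transmitted codeword must win by a margin linear in the blocklength $n$, or if $q$ is rational and the error probability is $o(1/n)$. Molina and Guill\'en i F\`abregas \cite{MG} proved the analog of the conjecture for a stochastic decoder. For the maximum-metric decoder the conjecture is listed as open in \cite{Scarlett26}.

This paper proves that the product-space form of the inner bound in \cite[Theorem 3]{SB13} is the capacity region of the mismatched cognitive MAC whenever $(W,q)$ is \emph{regular} (Definition \ref{df:regular}). No margin is assumed, and the error probability need not even tend to zero. The Csisz\'ar--Narayan conjecture follows for regular pairs. These include all channels with a rational metric, all channels with positive entries with any metric, and all binary-input channels with any metric. The conjecture is not settled here for irregular pairs. For those it is shown to be equivalent to a continuity property of $C_q$.

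The proofs pass to a subcode whose words agree on a small set of coordinates. This operation is familiar from the wringing technique of Dueck \cite{Dueck} and Ahlswede \cite{Ahlswede}, and the idea of finding a good subcode in a bad code is due to Ahlswede and Dueck \cite{AD}. Here the coordinates are chosen by means of influence and variance inequalities. For an earlier use of such inequalities in coding, see Tillich and Z\'emor \cite{TZ}.

Sections \ref{sc:notation} and \ref{sc:prelim} contain notation and the known results that are used. The converse theorems for the cognitive MAC are stated in Section \ref{sc:mac} and discussed in Section \ref{sc:discussion}. Section \ref{sc:single} treats the single-user channel, and Section \ref{sc:conclusion} describes what remains open. The longer proofs are in the Appendix.

\section{Notation and Definitions}\label{sc:notation}

All alphabets are finite. Vectors are written in boldface, and $\bx_S$ is the restriction of $\bx$ to $S\subseteq\{1,\dots,n\}$. The type of a vector is its empirical distribution; there are at most $(n+1)^{|\calX|}$ types in $\calX^n$. A subscript on $H$, $I$ or the expectation $\bE$ indicates the underlying distribution. The base of $\log$ is $2$, and $h_2$ is the binary entropy function.

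We write $|z|^+=\max\{z,0\}$. For a rate-pair $\bR=(R_1,R_2)$ and $\gamma\ge0$, we put $|\bR-\gamma|^+=(|R_1-\gamma|^+,|R_2-\gamma|^+)$. Rates are non-negative. A maximum over the empty set is $-\infty$, and a minimum over it is $+\infty$.

\section{Preliminaries}\label{sc:prelim}

Let $W$ be a DMC from $\calX$ to $\calY$. As in \cite{SB13}, a metric is a function $q:\calX\times\calY\to\mathbb{R}$. It is extended to vectors, without normalization, by
\[
q(\bx,\by)=\sum_{i=1}^n q(x_i,y_i).
\]
Messages are equiprobable. Decoding is correct if the codeword of the transmitted message has a strictly larger metric than that of every other message. The average probability of correct decoding is denoted by $P_c$.

For $0\le\epsilon<1$, a rate $R$ is $\epsilon$-achievable if for all large $n$ there are codes with at least $2^{nR}$ messages such that $\liminf_n P_c\ge1-\epsilon$. The supremum of these rates is the $\epsilon$-capacity. For $\epsilon=0$ it is $C_q(W)$.

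For a distribution $P$ on $\calX\times\calY$, let
\[
\calL_0(P)=\{\tilde P:\ \tilde P_X=P_X,\ \tilde P_Y=P_Y,\ \bE_{\tilde P}\,q\ge\bE_P\,q\},
\qquad
I_{LM}(P)=\min_{\tilde P\in\calL_0(P)}I_{\tilde P}(X;Y).
\]
Applying these definitions to the product channel $W^k$ gives
\[
C_q^{(k)}(W)=\frac1k\sup_{Q}I_{LM}(Q\times W^k),\qquad C_q^{(\infty)}(W)=\sup_k C_q^{(k)}(W),
\]
where $Q$ ranges over the distributions on $\calX^k$. The supremum over $k$ is also the limit (see Appendix \ref{ap:noise}). It is known that $C_q^{(\infty)}(W)\le C_q(W)$ \cite{CK81,Hui,CN}, and the Csisz\'ar--Narayan conjecture asserts equality.

Three inequalities for product measures will be used. Let $Y_1,\dots,Y_n$ be independent with finite supports $\calY_1,\dots,\calY_n$. Let $\by^{i,b}$ be $\by$ with its $i$-th letter replaced by $b$. For a real function $F$ on $\prod_i\calY_i$, put
\[
F_i^-(\by)=\min_{b\in\calY_i}F(\by^{i,b}),\qquad F_i^+(\by)=\max_{b\in\calY_i}F(\by^{i,b}).
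\]
\begin{itemize}
\item The Efron--Stein inequality \cite[Theorem 3.1]{BLM} gives
\begin{equation}\label{eq:ES}
\operatorname{Var}F\le\sum_{i=1}^n\bE(F-F_i^-)^2 .
\end{equation}
\item The bounded differences inequality \cite[Theorem 6.2]{BLM} states that if $F_i^+-F_i^-\le L$ for all $i$, then for $s>0$,
\begin{equation}\label{eq:BD}
\Pr\{F-\bE F>s\}\le e^{-2s^2/(nL^2)}.
\end{equation}
The same bound holds for $-F$.
\item The theorem of Bourgain, Kahn, Kalai, Katznelson and Linial \cite[Theorem 1]{BKKKL} provides an absolute constant $c>0$ such that, for $\{0,1\}$-valued $F$,
\begin{equation}\label{eq:KKL}
\max_i\bE(F_i^+-F_i^-)\ge c\,(\bE F)(1-\bE F)\frac{\ln n}{n}.
\end{equation}
It is stated in \cite{BKKKL} for powers of one probability space. To obtain (\ref{eq:KKL}), write each $Y_i$ as a $\calY_i$-valued function of a uniform variable on $[0,1]$.
\end{itemize}

\section{The Mismatched Cognitive MAC}\label{sc:mac}

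Now let $\calX=\calX_1\times\calX_2$. An $(n,M_1,M_2)$ code for the cognitive MAC consists of words
\[
\bx(m_1,m_2)=\big(\bx_1(m_1),\bx_2(m_1,m_2)\big)\in\calX^n,\qquad 1\le m_1\le M_1,\quad 1\le m_2\le M_2 .
\]
The decoder maximizes $q$ over the message pairs, and ties are errors. The code has \emph{rates at least $\bR$} if $M_l\ge2^{nR_l}$ for $l=1,2$. The $\epsilon$-achievable rate-pairs are defined as in Section \ref{sc:prelim}, and their closure is denoted by $\calC_\epsilon$. The capacity region is $\calC_0$.

For $P=P_{X_1,X_2}\times W$, let $\calL_2(P)=\{\tilde P\in\calL_0(P):\tilde P_{X_1,Y}=P_{X_1,Y}\}$. Let $\calR^{sup}(P)$ be the set of rate-pairs satisfying
\begin{equation}\label{eq:sup}
\begin{aligned}
R_2&\le\min_{\tilde P\in\calL_2(P)}I_{\tilde P}(X_2;Y|X_1),\\
R_1+R_2&\le\min_{\tilde P\in\calL_0(P):\ I_{\tilde P}(X_1;Y)\le R_1}I_{\tilde P}(X_1,X_2;Y).
\end{aligned}
\end{equation}
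By \cite[Theorem 3]{SB13}, $\calR^{sup}(P)\subseteq\calC_0$. Define
\[
\calR^{(k)}=\bigcup_Q\frac1k\calR^{sup}(Q\times W^k),\qquad
\calR^{(\infty)}=\mbox{closure of }\bigcup_{k\ge1}\calR^{(k)} .
\]
Each of these regions is closed under decreasing the rates. A code for $W^k$ is a code for $W$, and it can be padded with a fixed letter to reach the lengths not divisible by $k$. Hence
\begin{equation}\label{eq:direct}
\calR^{(\infty)}\subseteq\calC_0 .
\end{equation}

The condition for the converse is expressed through the largest advantage that a letter $a'$ can have over a transmitted letter $a$:
\[
g(a,a')=\max_{y:\ W(y|a)>0}\big[q(a',y)-q(a,y)\big],\qquad a,a'\in\calX .
\]
A \emph{cycle} is a list $a_1,\dots,a_r$ of $r\ge2$ distinct letters of $\calX$. Its \emph{weight} is $g(a_1,a_2)+\dots+g(a_{r-1},a_r)+g(a_r,a_1)$.

\begin{definition}\label{df:regular}
The pair $(W,q)$ is \emph{regular} if no two cycle weights have a ratio that is both negative and irrational.
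\end{definition}

The main result is the following.

\begin{theorem}[Capacity Region and Strong Converse]\label{th:main}
If $(W,q)$ is regular, then
\[
\calC_0=\calR^{(\infty)} .
\]
Moreover, for every $\bR\notin\calR^{(\infty)}$ there is $\beta>0$ such that, for all large $n$, every code of length $n$ and rates at least $\bR$ has $P_c\le n^{-\beta}$.
\end{theorem}

Theorem \ref{th:main} is proved in Appendix \ref{ap:main}. When the channel has no zero entries the decay is exponential, as shown in Appendix \ref{ap:exp}.

\begin{theorem}[Exponential Strong Converse]\label{th:exp}
Suppose that $W(y|x)>0$ for all $x,y$, and let $q$ be arbitrary. For every $\bR\notin\calR^{(\infty)}$ there is $\beta>0$ such that, for all large $n$, every code of length $n$ and rates at least $\bR$ has $P_c\le e^{-\beta n}$.
\end{theorem}

The next theorem, proved in Appendix \ref{ap:eps}, does not require regularity.

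\begin{theorem}\label{th:eps}
For every $(W,q)$ and every $0<\epsilon<1$, $\calC_\epsilon=\calC_0$.
\end{theorem}

\section{Discussion - Mismatched Cognitive MAC}\label{sc:discussion}

\begin{itemize}
\item Regularity can be guaranteed by the channel alone or by the metric alone.

\begin{proposition}\label{pr:regular}
The pair $(W,q)$ is regular in each of the following cases:
(a) there is an output $y_0$ with $W(y_0|a)>0$ for all $a\in\calX$;
(b) $q$ takes rational values;
(c) $|\calX|=2$.
\end{proposition}
\begin{proof}
In case (a), $g(a,a')\ge q(a',y_0)-q(a,y_0)$. The right side sums to zero around a cycle, so no weight is negative. In case (b) all weights are rational. In case (c) there is only one cycle weight.
\end{proof}

\item For regular pairs, every inner bound is contained in $\calR^{(\infty)}$, including the binning region of \cite[Theorem 6]{SB13}. The example in \cite[Section V]{SB13}, where binning beats superposition coding, has a rational metric. The advantage of binning there disappears as the length $k$ of the blocks grows.

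\item The difficulty in the converse is that (\ref{eq:sup}) constrains only the \emph{expected} metric. A rare error in which a wrong codeword wins by a large amount can offset many correct decisions won by a small amount. This is why an error probability of $o(1/n)$ is assumed in \cite{SB18}.

The proof removes the imbalance by passing to a subcode. If all the codewords agree in coordinate $i$, the decoder ignores $Y_i$. It then does at least as well as if $Y_i$ had taken its most favorable value. By the Efron--Stein inequality, rare large errors force the existence of a coordinate in which this helps substantially. Fixing $\delta n$ coordinates of a code with error probability $\epsilon$ reduces the expected excess metric of the best wrong codeword to $O(\epsilon/\delta)$, uniformly in $n$. Regularity is used only to show that the transmitted codeword then usually wins by a fixed positive amount.
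\end{itemize}

\section{The Mismatched Single-User Channel}\label{sc:single}

A single-user DMC is a cognitive MAC in which $\calX_1$ has one letter. This yields the Csisz\'ar--Narayan conjecture for regular pairs.

\begin{theorem}\label{th:single}
For every DMC $W$ and metric $q$, the $\epsilon$-capacity equals $C_q(W)$ for all $0<\epsilon<1$. If $(W,q)$ is regular, and in particular in the three cases of Proposition \ref{pr:regular}, then
\[
C_q(W)=C_q^{(\infty)}(W).
\]
In that case, at any fixed rate above capacity $P_c$ tends to zero at least polynomially fast, and exponentially fast if $W$ has no zero entries.
\end{theorem}
\begin{proof}
When $|\calX_1|=1$, an $(n,M_1,M_2)$ code is the same as a single-user code with $M_1M_2$ messages. Also $\calL_2(P)=\calL_0(P)$ and $I_{\tilde P}(X_1;Y)=0$, so (\ref{eq:sup}) reduces to $R_1+R_2\le I_{LM}(P)$. Thus $\calR^{(\infty)}=\{\bR:R_1+R_2\le C_q^{(\infty)}(W)\}$, and the claims follow from Theorems \ref{th:main}--\ref{th:eps}.
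\end{proof}

Two known properties of $C_q^{(\infty)}(W)$ therefore pass to $C_q(W)$ for regular pairs. Every rate below capacity is achievable with exponentially small error probability \cite{CN}. Every such rate is also achievable when the transmitted codeword is required to win by a margin linear in $n$ \cite[Theorem 1]{SB18}.

For an arbitrary pair, the product-space rate is the part of the mismatch capacity that survives a small amount of added noise.

\begin{theorem}\label{th:noise}
Let $W_t(y|x)=(1-t)W(y|x)+t/|\calY|$. For every DMC $W$ and metric $q$,
\[
C_q^{(\infty)}(W)=\lim_{t\downarrow0}C_q(W_t).
\]
Consequently, the Csisz\'ar--Narayan conjecture holds for $(W,q)$ if and only if $t\mapsto C_q(W_t)$ is continuous at $t=0$.
\end{theorem}

Theorem \ref{th:noise} is proved in Appendix \ref{ap:noise}.

\section{Conclusion}\label{sc:conclusion}

For regular pairs, superposition coding over long blocks was shown to achieve the capacity region of the mismatched cognitive MAC, and the product-space LM rate was shown to be the single-user mismatch capacity. These are multi-letter characterizations, and no rate of convergence in $k$ is obtained.

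The conjecture remains open for irregular pairs. Such a pair has at least three inputs, a zero in every column of $W$, and a metric that is not rational. Regularity enters only through Lemma \ref{lm:gap}; without it, the constant $\tau$ of that lemma may shrink with $n$. Metrics that take the value $-\infty$ lie outside the model of \cite{SB13} and are not treated here.

\appendix

Throughout, $w$ is the smallest positive entry of $W$, and
\[
L=1+4\max_{x,y}|q(x,y)|,\qquad \rho(\delta)=h_2(\delta)+\delta\log|\calX|\quad(0<\delta\le\tfrac12).
\]
Note that $\rho(\delta)\to0$ as $\delta\to0$. The number of pairs $(S,\bx_S)$ with $|S|\le\delta n$ is
\begin{equation}\label{eq:count}
\sum_{j\le\delta n}\binom nj|\calX|^j\le2^{n\rho(\delta)} .
\end{equation}

For $B\subseteq\calX^n$ and $\bx\in B$, define
\[
G_{B,\bx}(\by)=\max_{\bx'\in B\setminus\{\bx\}}\big[q(\bx',\by)-q(\bx,\by)\big].
\]
With codebook $B$, the word $\bx$ is decoded correctly exactly when $G_{B,\bx}<0$. Removing other words from $B$ can only decrease $G_{B,\bx}$. Unless stated otherwise, probabilities and expectations involving this function refer to $\bY\sim W^n(\cdot|\bx)$, so that $\calY_i$ is the support of $W(\cdot|x_i)$.

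When $B$ and $\bx$ are fixed, write
\[
G_S=G_{B(S),\bx},\qquad B(S)=\{\bx'\in B:\ \bx'_S=\bx_S\}.
\]
The function $G_S$ is non-increasing in $S$ and does not depend on $\by_S$. Either it is identically $-\infty$, or it is finite and changes by at most $L$ when one letter of $\by$ changes. For every $b$,
\[
G_{S\cup\{i\}}(\by)=G_{S\cup\{i\}}(\by^{i,b})\le G_S(\by^{i,b}).
\]
Let $\varphi$ be non-decreasing, with $F=\varphi(G_S)$ and $\varphi(G_{S\cup\{i\}})$ finite. The last display gives $\varphi(G_{S\cup\{i\}})\le F_i^-$, and so
\begin{equation}\label{eq:pin}
\bE\varphi(G_S)-\bE\varphi(G_{S\cup\{i\}})\ \ge\ \bE(F-F_i^-)\ \ge\ w\,\bE(F_i^+-F_i^-).
\end{equation}
The second inequality holds because, given the other letters, $Y_i$ takes a value maximizing $F$ with probability at least $w$.

\subsection{Two Lemmas on Subcodes}

\begin{lemma}\label{lm:sub}
(a) If an $(n,M_1,M_2)$ code has $P_c\ge2u>0$, then there is a set $B$ of at least $uM_1M_2$ distinct codewords such that $\Pr\{G_{B,\bx}<0\}\ge u$ for all $\bx\in B$.

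(b) Suppose that each $\bx\in B$ is assigned a set $S(\bx)$ of at most $\delta n$ coordinates. Then there is $B'\subseteq B$ with $|B'|\ge2^{-n\rho(\delta)}|B|$ such that $G_{B',\bx}\le G_{S(\bx)}$ for all $\bx\in B'$.

(c) Let $B$ consist of at least $\alpha M_1M_2$ distinct codewords of an $(n,M_1,M_2)$ code, where $\alpha>0$. Then there is an $(n,M_1',M_2')$ code with $M_l'\ge\alpha M_l/2$ for $l=1,2$, whose codewords are distinct and lie in $B$.
\end{lemma}
\begin{proof}
(a) At least a fraction $u$ of the message pairs are decoded correctly with probability at least $u$. Their codewords are distinct, since a repeated codeword always produces a tie. Let $B$ be the set of these codewords.

(b) Partition $B$ according to the pair $(S(\bx),\bx_{S(\bx)})$, and let $B'$ be a largest part. The bound on its size follows from (\ref{eq:count}), and $B'\subseteq B(S(\bx))$ for each $\bx\in B'$.

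(c) Mark one message pair for each word of $B$. The values of $m_1$ that have fewer than $\alpha M_2/2$ marked pairs account for at most $\alpha M_1M_2/2$ marked pairs. Hence at least $\alpha M_1/2$ values of $m_1$ have at least $\alpha M_2/2$ marked pairs each. For each of these, keep $\lceil\alpha M_2/2\rceil$ marked pairs and renumber $m_2$. The renumbering may depend on $m_1$, because encoder 2 knows $m_1$.
\end{proof}

The next lemma adapts the single-user argument of \cite[Lemma 1]{SB18}.

\begin{lemma}\label{lm:region}
Consider an $(n,M_1,M_2)$ code of rates at least $\bR$. Let $B$ be a set of at least $2^{-n\gamma}M_1M_2$ distinct codewords, and let $\tau>0$. If
\[
\bE|G_{B,\bx}+\tau|^+\le\tau\theta\qquad\mbox{for all }\bx\in B,
\]
then $|\bR-\gamma'|^+\in\calR^{(n)}$, where $\gamma'=\gamma+\theta\log|\calX|+2/n$.
\end{lemma}
\begin{proof}
Lemma \ref{lm:sub}(c) gives a code with codeword set $B'\subseteq B$ and $\log M_l'\ge n(R_l-\gamma)-1$. Let $Q$ be uniform on $B'$, let $P=Q\times W^n$, and put $s=(n\log|\calX|)/\tau$.

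Take any $\tilde P\in\calL_0(P)$. Under $\tilde P$ the input lies in $B'$. Jensen's inequality, applied for each value of $\bY$, gives
\[
H_{\tilde P}(\bX|\bY)+s\,\bE_{\tilde P}\,q(\bX,\bY)\le\bE_{\tilde P}\log\sum_{\bx'\in B'}2^{sq(\bx',\bY)} .
\]
Now use $\tilde P_{\bY}=P_{\bY}$, $\bE_{\tilde P}\,q\ge\bE_P\,q$ and $|B'|\le2^{s\tau}$, followed by $\log(1+2^z)\le1+|z|^+$:
\begin{align*}
H_{\tilde P}(\bX|\bY)&\le\bE_P\log\sum_{\bx'\in B'}2^{s[q(\bx',\bY)-q(\bX,\bY)]}\\
&\le\bE_P\log\big(1+2^{s[G_{B,\bX}(\bY)+\tau]}\big)\\
&\le1+n\theta\log|\calX|\triangleq\kappa .
\end{align*}
Under $Q$ we have $H(\bX)=\log M_1'M_2'$ and $H(\bX_1)\le\log M_1'$, so $H(\bX_2|\bX_1)\ge\log M_2'$. Also $H_{\tilde P}(\bX_2|\bX_1,\bY)\le H_{\tilde P}(\bX|\bY)$. Therefore
\begin{equation}\label{eq:two}
I_{\tilde P}(\bX_2;\bY|\bX_1)\ge|\log M_2'-\kappa|^+,\qquad
I_{\tilde P}(\bX_1,\bX_2;\bY)\ge|\log M_1'M_2'-\kappa|^+ .
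\end{equation}

Let $r_l=n|R_l-\gamma'|^+$. Then $r_l\le|\log M_l'-\kappa|^+$, and hence $r_1+r_2\le|\log M_1'M_2'-\kappa|^+$. Both minima in (\ref{eq:sup}) are over subsets of $\calL_0(P)$, so (\ref{eq:two}) shows that $(r_1,r_2)\in\calR^{sup}(P)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{ap:main}

The first lemma makes the error probability small. Its proof is the coalition argument of Kahn, Kalai and Linial \cite{KKL}, applied through (\ref{eq:pin}).

\begin{lemma}\label{lm:boost}
Let $(W,q)$ be arbitrary, $0<\delta\le\frac12$ and $\beta=wc\delta/4$. For all large $n$, all $B\subseteq\calX^n$ and all $\bx\in B$ with $\Pr\{G_{B,\bx}<0\}\ge n^{-\beta}$, there is $S$ with $|S|\le\delta n$ and $\Pr\{G_S\ge0\}\le n^{-\beta}$.
\end{lemma}
\begin{proof}
Put $\eta=wc(\ln n)/n$, which is less than $1$ for large $n$. Given $S$, let $u=\Pr\{G_S<0\}$. Apply (\ref{eq:KKL}) and (\ref{eq:pin}) to $F=1\{G_S\ge0\}$. They give an index $i$ for which $u'=\Pr\{G_{S\cup\{i\}}<0\}$ satisfies $u'\ge u+\eta u(1-u)$. Either $u'=1$, or
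\[
\frac{u'}{1-u'}\ge\frac{u}{1-u}\cdot\frac{1+\eta(1-u)}{1-\eta u}\ge(1+\eta)\frac{u}{1-u}.
\]
Start from $S=\emptyset$ and add $\lfloor\delta n\rfloor$ such indices in turn. If $u$ reaches $1$, we are done. Otherwise, since $(1+\eta)^{\lfloor\delta n\rfloor}\ge n^{2\beta}$ for large $n$, the ratio $u/(1-u)$ grows from at least $n^{-\beta}$ to at least $n^{\beta}$. Then $1-u\le n^{-\beta}$.
\end{proof}

The second lemma says that, for a regular pair, a near tie is one letter away from an error.

\begin{lemma}\label{lm:gap}
If $(W,q)$ is regular, there is $\tau>0$, independent of $n$, with the following property. Suppose that $\bx$ and $\bx'$ have the same type, $W^n(\by|\bx)>0$, and
\[
-\tau<q(\bx',\by)-q(\bx,\by)<0 .
\]
Then $q(\bx',\by^{i,b})\ge q(\bx,\by^{i,b})$ for some $i$ and some $b$ with $W(b|x_i)>0$.
\end{lemma}
\begin{proof}
We first find $\tau_1>0$ such that no finite sum of cycle weights, with repetitions allowed, lies in $(-\tau_1,0)$. If no weight is negative, any $\tau_1$ will do. If some weight is negative and none is positive, take the least absolute value of a negative weight. If both signs occur, regularity makes every positive weight a rational multiple of every negative one. The finitely many weights are then integer multiples of a single number $\tau_1>0$.

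The numbers $g(a,a')-[q(a',y)-q(a,y)]$ with $W(y|a)>0$ are non-negative. Let $\tau_2$ be the least positive one, or $1$ if there is none. Put $\tau=\min\{\tau_1,\tau_2\}$.

Draw an edge from $x_i$ to $x_i'$ for each $i$ with $x_i\ne x_i'$. Since the types agree, each letter has equal in-degree and out-degree, so the edges split into cycles. As $g(a,a)=0$, the number $\sum_ig(x_i,x_i')$ is a sum of cycle weights. It therefore differs from $q(\bx',\by)-q(\bx,\by)$. Hence for some $i$,
\[
g(x_i,x_i')-[q(x_i',y_i)-q(x_i,y_i)]\ge\tau .
\]
Take $b$ to be an output letter attaining $g(x_i,x_i')$.
\end{proof}

The third lemma is the main step. It converts a small error probability into the hypothesis of Lemma \ref{lm:region}.

\begin{lemma}\label{lm:hinge}
Let $(W,q)$ be regular, with $\tau$ as in Lemma \ref{lm:gap}. Let all words of $B\subseteq\calX^n$ have the same type, and let $\bx\in B$ satisfy $\Pr\{G_{B,\bx}\ge0\}\le\epsilon$, where $0<\epsilon\le\frac12$. For every integer $1\le m\le n$ there is $S$ with $|S|\le2m$ and
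\[
\bE|G_S+\tau|^+\le\Big(2L+\tau+\frac{\tau}{w}\Big)\frac{\epsilon n}{m}.
\]
\end{lemma}
\begin{proof}
Define
\[
A(S)=\bE|G_S|^+,\qquad p(S)=\Pr\{G_S\ge0\},\qquad \nu(S)=\Pr\{-\tau<G_S<0\}.
\]
Both $A$ and $p$ are non-increasing in $S$, and $p(S)\le\epsilon$ for all $S$.

\emph{Step 1: reducing $A$.} Let $F=|G_S|^+$. Since $\Pr\{F>0\}\le\epsilon$, the Cauchy--Schwarz inequality gives $A(S)^2\le\epsilon\,\bE F^2$. Hence
\[
\operatorname{Var}F\ge\Big(\frac1\epsilon-1\Big)A(S)^2\ge\frac{A(S)^2}{2\epsilon}.
\]
On the other hand $0\le F-F_i^-\le L$, so (\ref{eq:ES}) and (\ref{eq:pin}) give
\[
\operatorname{Var}F\le L\sum_i\bE(F-F_i^-)\le L\sum_i\big[A(S)-A(S\cup\{i\})\big].
\]
Thus for some $i$, the numbers $A=A(S)$ and $A'=A(S\cup\{i\})$ satisfy $A-A'\ge A^2/(2\epsilon Ln)$. Either $A'=0$, or
\[
\frac1{A'}-\frac1A=\frac{A-A'}{AA'}\ge\frac{A-A'}{A^2}\ge\frac1{2\epsilon Ln}.
\]
Starting from $\emptyset$, at most $m$ such steps lead to a set $S$ with $A(S)\le2L\epsilon n/m$.

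\emph{Step 2: reducing $\nu$.} Now let $F=1\{G_S\ge0\}$. Suppose that $W^n(\by|\bx)>0$ and $-\tau<G_S(\by)<0$, so that $F(\by)=0$. Lemma \ref{lm:gap}, applied to a word attaining $G_S(\by)$, shows that $F_i^+(\by)-F_i^-(\by)=1$ for some $i$. By (\ref{eq:pin}),
\[
\sum_i\big[p(S)-p(S\cup\{i\})\big]\ge w\,\nu(S).
\]
So whenever $\nu(S)>\epsilon n/(wm)$, adding a suitable index lowers $p$ by more than $\epsilon/m$. Since $0\le p\le\epsilon$, this can happen fewer than $m$ times. Continuing from the set of Step 1, we reach $S$ with $|S|\le2m$ and $\nu(S)\le\epsilon n/(wm)$.

\emph{Step 3.} Pointwise, $|G_S+\tau|^+\le|G_S|^++\tau1\{G_S>-\tau\}$. Therefore
\[
\bE|G_S+\tau|^+\le A(S)+\tau p(S)+\tau\nu(S).
\]
The lemma follows from Steps 1 and 2 and from $p(S)\le\epsilon\le\epsilon n/m$.
\end{proof}

To prove the theorem, let $\bR\notin\calR^{(\infty)}$. Since $\calR^{(\infty)}$ is closed, $|\bR-\gamma|^+\notin\calR^{(\infty)}$ for some $\gamma>0$. Choose $\delta$ with $2\rho(\delta)<\gamma$, and take $\beta$ from Lemma \ref{lm:boost}. Suppose that for arbitrarily large $n$ there is a code of rates at least $\bR$ with $P_c\ge2n^{-\beta}$.

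Apply Lemma \ref{lm:sub}(a) with $u=n^{-\beta}$, then Lemma \ref{lm:boost} to each word, and then Lemma \ref{lm:sub}(b). This gives a set $B_1$ of codewords with
\begin{equation}\label{eq:B1}
|B_1|\ge n^{-\beta}2^{-n\rho(\delta)}M_1M_2,\qquad
\Pr\{G_{B_1,\bx}\ge0\}\le n^{-\beta}\quad\mbox{for all }\bx\in B_1 .
\end{equation}
Keep only the words of the most frequent type in $B_1$. Apply Lemma \ref{lm:hinge} to each of them, with $\epsilon=n^{-\beta}$ and $m=\lfloor\delta n/2\rfloor$, and then apply Lemma \ref{lm:sub}(b) again. This gives a set $B_2$ with
\[
|B_2|\ge n^{-\beta}(n+1)^{-|\calX|}2^{-2n\rho(\delta)}M_1M_2,\qquad
\max_{\bx\in B_2}\bE|G_{B_2,\bx}+\tau|^+=O(n^{-\beta}),
\]
where the implied constant depends only on $W$, $q$ and $\delta$.

By Lemma \ref{lm:region}, $|\bR-\gamma_n|^+\in\calR^{(n)}$ with $\gamma_n\to2\rho(\delta)<\gamma$. For large $n$ this implies $|\bR-\gamma|^+\in\calR^{(\infty)}$, a contradiction. Hence for all large $n$, every code of rates at least $\bR$ has $P_c<2n^{-\beta}\le n^{-\beta/2}$. In particular $\calC_0\subseteq\calR^{(\infty)}$, and (\ref{eq:direct}) gives equality. \qed

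\subsection{Proof of Theorem \ref{th:exp}}\label{ap:exp}

For a channel with no zero entries, fixing coordinates creates a margin linear in $n$.

\begin{lemma}\label{lm:linear}
Suppose that $W$ has no zero entries, and let $0<\delta\le\frac12$. There are $\lambda,\beta>0$ such that the following holds for all large $n$. Every $(n,M_1,M_2)$ code with $P_c\ge2e^{-\beta n}$ contains a set $B$ of at least $2^{-n(2\rho(\delta)+\delta)}M_1M_2$ distinct codewords with
\[
\Pr\{G_{B,\bx}>-\lambda n\}\le e^{-\beta n}\qquad\mbox{for all }\bx\in B.
\]
\end{lemma}
\begin{proof}
Call $a,a'\in\calX$ equivalent if $q(a',y)-q(a,y)$ does not depend on $y$. Let $d(\bx,\bx')$ be the number of coordinates in which $x_i$ and $x_i'$ are inequivalent. Let $\bar q(a)$ be the uniform average of $q(a,y)$ over $y\in\calY$.

Since $W$ has no zero entries, $g(a,a')-[\bar q(a')-\bar q(a)]$ is zero for equivalent letters and positive otherwise. Let $\sigma$ be its least positive value, or $1$ if there is none; in either case $\sigma\le L$. For words of the same type the terms $\bar q$ cancel, so
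\begin{equation}\label{eq:dist}
\sum_ig(x_i,x_i')\ge\sigma\,d(\bx,\bx').
\end{equation}
For the same reason, two words of the same type with $d(\bx,\bx')=0$ have equal metrics for every $\by$. Set
\[
D=\sigma\delta n,\qquad\lambda=\sigma w\delta^2/8,\qquad\beta=2\lambda^2/L^2 .
\]
Note that $\lambda n=w\delta D/8$ and $\beta\log e<\delta$.

\emph{Step 1: separating the words.} Apply Lemma \ref{lm:sub}(a) with $u=e^{-\beta n}$, and keep the words of the most frequent type. Each of them is decoded correctly with positive probability, so no two have $d=0$. They therefore have distinct sequences of equivalence classes. By (\ref{eq:count}), at most $2^{n\rho(\delta)}$ of them lie within $d$-distance $\delta n$ of any one. Greedy selection gives a set $B_1$ whose words have pairwise distances greater than $\delta n$, with
\[
|B_1|\ge e^{-\beta n}(n+1)^{-|\calX|}2^{-n\rho(\delta)}M_1M_2 .
\]

\emph{Step 2: creating the margin.} Fix $\bx\in B_1$ and define $G_S$ with respect to $B_1$. We claim that $\Pr\{G_S>-\lambda n\}\le e^{-\beta n}$ for some $S$ with $|S|\le\delta n$. This is clear if $G_S\equiv-\infty$ for some such $S$. Assume otherwise, and put $\mu(S)=\bE G_S$. Since $\Pr\{G_\emptyset<0\}\ge e^{-\beta n}$, inequality (\ref{eq:BD}) gives $\mu(\emptyset)\le\lambda n$.

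Let $|S|<\lfloor\delta n\rfloor$ and $F=G_S$, and let $\bx'$ attain $G_S(\by)$. Then
\[
F_i^+(\by)-F(\by)\ge g(x_i,x_i')-[q(x_i',y_i)-q(x_i,y_i)].
\]
Summing over $i$ and using (\ref{eq:dist}) yields $\sum_i(F_i^+-F_i^-)\ge D-F$. By (\ref{eq:pin}), some $i$ satisfies
\[
D-\mu(S\cup\{i\})\ge\Big(1+\frac wn\Big)\big(D-\mu(S)\big).
\]
Starting from $\emptyset$, after $\lfloor\delta n\rfloor\ge\delta n/2$ such steps we have
\[
D-\mu(S)\ge\Big(1+\frac{w\delta}2\Big)\Big(1-\frac{w\delta}8\Big)D\ge\Big(1+\frac{w\delta}4\Big)D .
\]
Thus $\mu(S)\le-2\lambda n$, and the claim follows from (\ref{eq:BD}).

Lemma \ref{lm:sub}(b) now gives $B$. It has the stated size for large $n$ because $\beta\log e<\delta$.
\end{proof}

Let $\bR\notin\calR^{(\infty)}$. Choose $\gamma>0$ with $|\bR-\gamma|^+\notin\calR^{(\infty)}$, and then $\delta$ with $2\rho(\delta)+\delta<\gamma$. Take $\lambda,\beta$ from Lemma \ref{lm:linear}. Suppose that for arbitrarily large $n$ there is a code of rates at least $\bR$ with $P_c\ge2e^{-\beta n}$, and let $B$ be the set given by that lemma. Since $G_{B,\bx}\le Ln$,
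\begin{equation}\label{eq:linhinge}
\bE|G_{B,\bx}+\lambda n|^+\le(L+\lambda)\,n\Pr\{G_{B,\bx}>-\lambda n\}.
\end{equation}
So Lemma \ref{lm:region} applies with $\tau=\lambda n$ and $\theta=(1+L/\lambda)e^{-\beta n}$. For large $n$ it gives $|\bR-\gamma|^+\in\calR^{(n)}$, a contradiction. Hence $P_c<2e^{-\beta n}\le e^{-\beta n/2}$ for all large $n$. \qed

\subsection{Proof of Theorem \ref{th:eps}}\label{ap:eps}

Let $\bR$ be $\epsilon$-achievable. Fix $\delta$ and take $\beta$ from Lemma \ref{lm:boost}. For all large $n$ there is a code of rates at least $\bR$ with $P_c\ge(1-\epsilon)/2\ge2n^{-\beta}$. The derivation of (\ref{eq:B1}) did not use regularity, so it applies to this code.

By Lemma \ref{lm:sub}(c), for large $n$ the set $B_1$ contains a code of rates at least $|\bR-2\rho(\delta)|^+$. Its error probability is at most $n^{-\beta}$, so $|\bR-2\rho(\delta)|^+\in\calC_0$. Letting $\delta\to0$ gives $\bR\in\calC_0$. Thus $\calC_\epsilon\subseteq\calC_0$, and the opposite inclusion is immediate. \qed

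\subsection{Proof of Theorem \ref{th:noise}}\label{ap:noise}

Fix $k$ and a distribution $Q$ on $\calX^k$, and put $P_t=Q\times W_t^k$. Let $\tilde P_t$ attain $I_{LM}(P_t)$. As $t\downarrow0$, every limit point of $\tilde P_t$ lies in $\calL_0(P_0)$. By compactness and the continuity of mutual information, $\liminf_{t\downarrow0}I_{LM}(P_t)\ge I_{LM}(P_0)$. Since $C_q(W_t)\ge I_{LM}(P_t)/k$, and $k$ and $Q$ are arbitrary,
\begin{equation}\label{eq:lower}
\liminf_{t\downarrow0}C_q(W_t)\ge C_q^{(\infty)}(W).
\end{equation}

For the other direction, fix $0<t\le\frac14$, $0<\delta\le\frac12$, and a rate $R$ achievable over $W_t$. Apply Lemma \ref{lm:linear} to $W_t$, with $M_1=1$. For all large $n$ it gives a set $B$, containing at least a fraction $2^{-n(2\rho(\delta)+\delta)}$ of the words of a code of rate at least $R$, such that for each $\bx\in B$,
\[
\Pr\{G_{B,\bx}(\bY')>-\lambda n\}\le e^{-\beta n},\qquad\bY'\sim W_t^n(\cdot|\bx).
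\]

Fix $\bx\in B$ and let $\bY\sim W^n(\cdot|\bx)$. Independently of $\bY$, form a random set $S$ by including each index independently with probability $t$. Replacing the letters $Y_i$, $i\in S$, by independent uniform letters produces $\bY'\sim W_t^n(\cdot|\bx)$. Since $G_S$ ignores the coordinates in $S$,
\[
G_S(\bY)=G_S(\bY')\le G_{B,\bx}(\bY').
\]
By Markov's inequality, $|S|\le2tn$ with probability at least $\frac12$. Hence some fixed set $S$ with $|S|\le2tn$ satisfies
\[
\Pr\{G_S(\bY)>-\lambda n\}\le2e^{-\beta n}.
\]

Apply Lemma \ref{lm:sub}(b) with $2t$ in place of $\delta$. Then apply (\ref{eq:linhinge}) and Lemma \ref{lm:region} to the channel $W$, with $\tau=\lambda n$. The result is
\[
\liminf_{n\to\infty}C_q^{(n)}(W)\ge R-2\rho(\delta)-\delta-\rho(2t).
\]
Letting $\delta\to0$, then $R\to C_q(W_t)$, and then $t\to0$ gives
\[
C_q^{(\infty)}(W)\ge\liminf_{n\to\infty}C_q^{(n)}(W)\ge\limsup_{t\downarrow0}C_q(W_t).
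\]
Together with (\ref{eq:lower}), this proves the theorem. It also shows that $C_q^{(n)}(W)$ converges to $C_q^{(\infty)}(W)$. \qed

\end{document}
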